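\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,hyperref}
\newcommand{\ix}{\mathscr X}\newcommand{\iy}{\mathscr Y}
\newcommand{\cs}{\mathscr S}\newcommand{\Rb}{\mathscr R}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cC}{\mathcal C}
\newcommand{\cP}{\mathcal P}\newcommand{\cU}{\mathcal U}\newcommand{\cH}{\mathcal H}
\newcommand{\bA}{\overline{\mathcal A}}\newcommand{\bB}{\overline{\mathcal B}}
\newcommand{\M}{\mathfrak M}\newcommand{\Sy}{\mathfrak S}\newcommand{\one}{\mathbf 1}
\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}\newcommand{\Sp}{\mathbb S}
\newcommand{\CP}{\mathbb{CP}}
\DeclareMathOperator{\Map}{Map}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\Irr}{Irr}
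\DeclareMathOperator{\El}{El}\DeclareMathOperator{\pic}{pic}
\DeclareMathOperator*{\colim}{colim}
\newtheorem*{result}{Main Results}
\newtheorem{conseq}{Corollary}
\newtheorem{quest}{Question}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{crl}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\begin{document}
\title[Symplectic resolutions and inertial Thom spectra]{The Hyper-K\"ahler Resolution Conjecture in Stable Homotopy Theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\ix$ be a symplectic orbifold whose stabilizers preserve Lagrangian subspaces, such as a cotangent bundle, and let $Y$ be a projective crepant resolution of its coarse space. We determine the stable homotopy type of $Y$, together with its cup product, away from $2$ and the orders of the stabilizers. After adjoining roots of unity, $Y$ is stably the Thom spectrum of the age class on the inertia stack $I\ix$, and its cup product is a Pontryagin--Thom lift of the Chen--Ruan product.

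Thus, for these orbifolds, Ruan's Hyper-K\"ahler Resolution Conjecture holds in every multiplicative cohomology theory with such coefficients, compatibly with all stable operations. In topological K-theory, the inertial Adams operations of Edidin, Jarvis and Kimura become the ordinary Adams operations of $Y$. As an example, we show that manifolds of $K3^{[n]}$ type are stably wedges of spheres at every odd prime $p>n$.
\end{abstract}
\maketitle

\section{Introduction}

Chen and Ruan \cite{CR} attached to a complex orbifold $\ix$ a graded ring supported on its inertia stack $I\ix$. Ruan's Hyper-K\"ahler Resolution Conjecture (HKRC) \cite{Ru} predicts that, when $\ix$ is holomorphic symplectic, this ring is the complex cohomology ring of any crepant resolution $Y$. Jarvis, Kaufmann and Kimura \cite{JKK} formulated a K-theoretic version. They also showed that the orbifold product is governed by a single class $\cs\in K(I\ix)_{\mathbb Q}$, whose rank is the age.

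Edidin, Jarvis and Kimura \cite{EJK} asked how much more of $Y$ can be seen from the orbifold. They introduced the inertial Adams operations
\begin{equation}\label{eq:psi}
\widetilde\psi^j(x)=\psi^j(x)\,\theta^j(\cs^*),
\end{equation}
where $\theta^j$ is the Bott class, and conjectured a $\lambda$-ring form of the HKRC for cotangent bundles of quotients by diagonalizable groups. They verified it for $\mathbb P(1,2)$ and $\mathbb P(1,3)$, where the operations also reveal the integral K-theory of the resolution. Kimura and Sweet \cite{KS} treated $\mathbb P(1,n)$.

Formula \eqref{eq:psi} is the formula for the Adams operations of a Thom space. This suggests that $Y$ should \emph{be} the Thom spectrum $(I\ix)^{\cs}$. We prove that it is.

Call a symplectic orbifold \emph{locally polarized} if each stabilizer preserves a Lagrangian subspace of the tangent space. Cotangent bundles of arbitrary orbifolds have this property. So do symplectic orbifolds with Abelian stabilizers, symmetric powers of smooth symplectic surfaces, and generalized Kummer orbifolds. Let $N$ be a common multiple of the orders of the stabilizers, put
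\[
R=\Z[1/2N,\ e^{\pi i/2N}],
\]
and let $\Lambda$ be the sphere spectrum with $2N$ inverted and the same root of unity adjoined. In Section~\ref{sec:product} we lift the orbifold product to a \emph{stringy product} on the $\Lambda$-valued cohomotopy of $(I\ix)^{\cs}$.

\begin{result}
Let $\ix$ be a smooth separated Deligne--Mumford stack of finite type over $\C$ with trivial generic stabilizer. Assume that it is symplectic and locally polarized, and let $\pi\colon Y\to X$ be a projective crepant resolution of its coarse space.
\begin{enumerate}
\item[(a)] There is an equivalence of $\Lambda$-modules
\[
\Lambda\wedge Y_+\simeq\Lambda\wedge(I\ix)^{\cs}
\]
whose dual carries the stringy product to the cup product, up to homotopy. It is induced by an equivalence of sheaves on $X$ (Theorem~\ref{thm:main}). Hence for each ring spectrum $E$ there is a ring isomorphism
\[
(E\wedge\Lambda)^*\big((I\ix)^{\cs}\big)\cong E^*(Y)\otimes R,
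\]
and these isomorphisms commute with all stable operations.
\item[(b)] There is an isomorphism of graded rings $H^*_{CR}(\ix;R)\cong H^*(Y;R)$, torsion included. For each prime $p\nmid 2N$ there is one with coefficients in $R/p$, under which the total Steenrod power of $Y$ becomes $x\mapsto P(x)\,q(\cs)$. Here $q$ is the multiplicative class with $q(\mathcal L)=1+c_1(\mathcal L)^{p-1}$ on line bundles.
\item[(c)] The topological K-theory $(KU\wedge\Lambda)^0(I\ix)$, with the orbifold product, is isomorphic as a ring to $KU^0(Y)\otimes R$. After $j$ is inverted, the isomorphism carries $\widetilde\psi^j$ to $\psi^j$.
\end{enumerate}
\end{result}

All operations are extended $R$-linearly. We draw two consequences.

\begin{conseq}\label{cor:intro}\hfill
\begin{enumerate}
\item[(a)] Let $\iy$ be any smooth separated Deligne--Mumford stack of finite type with trivial generic stabilizer, and let $Z$ be a projective crepant resolution of the coarse space of $T^*\iy$. With complex coefficients, the augmentation completion of the topological virtual K-theory of $\iy$ is isomorphic as a $\lambda$-ring to the topological K-theory of $Z$.
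\item[(b)] Let $Y$ be of $K3^{[n]}$ type, or of generalized Kummer type and dimension $2n-2$. For every odd prime $p>n$, the $p$-local suspension spectrum of $Y$ is a wedge of spheres.
\end{enumerate}
\end{conseq}

Part (a) is the topological form of the conjecture of \cite{EJK}, with no restriction on the group.

Earlier work on the HKRC has mostly used a field of characteristic zero as coefficients. The conjecture is known for Hilbert schemes of points on K3 and Abelian surfaces by Lehn--Sorger, Fantechi--G\"ottsche and Uribe \cite{LS,FG,Ur}, and for linear quotients by Ginzburg--Kaledin \cite{GK}. Fu, Tian and Vial proved motivic versions for these Hilbert schemes, for generalized Kummer varieties and for surfaces \cite{FTV,FT1,FT2}. For the Hilbert--Chow morphism of other surfaces see Nesterov \cite{Ne}. An additive decomposition of generalized Kummer varieties, integral away from small primes, appears in \cite{Zo}. The closest local result is that of Bonnaf\'e and Shan \cite[Theorem B]{BS}, extending Vasserot \cite{Va}: the circle-equivariant complex cohomology of a resolution of $(W\oplus W^*)/G$ is a Rees algebra of the center of $\C G$. Section~\ref{sec:local} establishes an integral form of that theorem, at the level of sheaves, which is canonical enough to be glued.

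Our method is to lift this correspondence from $R$ to $\Lambda$. On a given orbifold the obstructions involve the stable homotopy groups of spheres in a large range, so we solve the problem for all orbifolds at once, compatibly with their products. The universal orbifold is built, as a commutative algebra, by freely attaching one cell for each \emph{irreducible} singularity. The dimension of such a singularity is small compared with any prime $p\nmid2N$, and the singularity has a circle of symmetries. In that range of dimensions, the Segal conjecture shows that equivariant stable maps are determined by homology and that they extend without obstruction.

\begin{rem}
The results have three limitations. We treat topological K-theory only, and do not prove the algebraic form of the conjecture of \cite{EJK}. Products are compared up to homotopy, with no claim about $E_\infty$-structures. Finally, the circle action is essential to the proof, so stabilizers which preserve no Lagrangian, such as those of Kleinian singularities of types $D$ and $E$, are not covered.
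\end{rem}

\begin{quest}
Does part (a) of the Main Results hold for every symplectic orbifold with a projective crepant resolution?
\end{quest}

\subsection{Outline of the paper}
Section~\ref{sec:back} describes the local models and defines the stringy product. Section~\ref{sec:local} constructs the local correspondence over $R$. The computation in equivariant stable homotopy is in Section~\ref{sec:circle}, and the cell structure of the universal orbifold is in Section~\ref{sec:cells}. We combine these in Section~\ref{sec:lift}, and finish with examples and the proof of Corollary~\ref{cor:intro}.

\section{Background material}\label{sec:back}

\subsection{Notation}
Orbifolds are complex analytic and effective. The \emph{moving part} of a representation $E$ of a finite group $G$ is $E/E^G$, which we identify with the sum of the nontrivial isotypic components. We write $T$ for the unit circle, $L$ for its standard character, and $t=c_1(L)$.

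Sheaves, limits and colimits are understood in the $\infty$-categorical sense. The spectrum $\Lambda$ is the $E_\infty$-ring \'etale over $\Sp[1/2N]$ with $\pi_0\Lambda=R$ \cite[7.5.0.6]{HA}. Additively it is a finite sum of copies of $\Sp[1/2N]$. A bar denotes extension of scalars from $\Lambda$ to $R$.

\subsection{Linear models}
\begin{df}
A \emph{model} $\tau=(V,G,Y)$ of \emph{rank} $n$ consists of a symplectic vector space $V$ of dimension $2n$, a finite group $G\subset\mathrm{Sp}(V)$, and a projective crepant resolution $\pi\colon Y\to V/G$. We require that $V^G=0$, that the exponent of $G$ divide $N$, and that $G$ preserve a Lagrangian. A \emph{type} is an isomorphism class of models.

Let $\Aut(\tau)$ be the group of elements of $\mathrm{Sp}(V)$ which normalize $G$ and lift to $Y$, and put $\Pi_\tau=\Aut(\tau)/G$. A \emph{polarization} is a $G$-invariant Lagrangian splitting $V=W\oplus W^*$. Given one, $T$ acts with weight $1$ on $W$ and weight $-1$ on $W^*$.
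\end{df}

The next lemma is standard; compare \cite{Ka}.

\begin{lm}\label{lm:models}\hfill
\begin{enumerate}
\item[(a)] In a linear chart at any point, a pair $(\ix,Y)$ as in the Main Results is the product of a model with a manifold.
\item[(b)] For any model, the centralizer of $G$ in $\GL(V)$ acts on $Y$.
\item[(c)] If $(V,G)$ is a product, then $Y$ is the corresponding product.
\end{enumerate}
\end{lm}
\begin{proof}
Since $X$ is $\mathbb Q$-factorial, $Y$ is locally the blowup of $\pi_*\mathcal O(-D)$ for an exceptional divisor $D$ with $-D$ relatively ample. Let $Y_1\subset Y$ lie over the points at which the moving part has dimension at most two. The map $\pi$ is semismall \cite{Ka}, so $Y\smallsetminus Y_1$ has codimension at least two. On $Y_1$ it is the minimal resolution of a transversal singularity of type $A$.

The ideal is therefore specified by orders of vanishing along the exceptional divisors of this minimal resolution. In a linear chart these divisors lie over dense open subsets of linear subspaces. The same orders thus define an ideal on $V/G$, where $V$ is the moving part, which pulls back to the given one. It is invariant under the centralizer of $G$, because that group is connected. Its blowup is a crepant resolution near the origin, and hence everywhere by scaling. This proves (a) and (b).

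For (c), apply (a) at general points of the two factors to get a resolution of each factor. Their product agrees with $Y$ in codimension one and has the same relatively ample divisor, so it is $Y$.
\end{proof}

The model at a point $v\in V$ is called the \emph{slice} at $v$. Its group $G_v$ is called a \emph{parabolic} subgroup. For $v\ne0$ the slice has smaller rank.

In any model, $G$ is generated by complex reflections of $W$ \cite{Ka,Ve}. So each model is uniquely a product of \emph{irreducible} ones, in which $W$ is irreducible. By work of Etingof--Ginzburg, Gordon and Ginzburg--Kaledin, completed by Bellamy \cite[Corollary 1.2]{Be}, the group of an irreducible model of rank $n$ is one of
\begin{equation}\label{eq:list}
\Sy_{n+1},\qquad G(m,1,n)=\mu_m\wr\Sy_n\quad(m\ge2),\qquad G_4\quad(n=2).
\end{equation}

\begin{lm}\label{lm:small}
Let $\tau$ be irreducible of rank $n$. Then $n\le p-1$ for every prime $p\nmid2N$. The image of $T$ is a maximal torus in a maximal compact subgroup of $\Pi_\tau$, and its Weyl group has order dividing $4$.
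\end{lm}
\begin{proof}
The first claim follows from \eqref{eq:list}. The identity component of $\Aut(\tau)$ centralizes $G$, so $T$ is maximal by Schur's lemma. Its normalizer preserves or exchanges $W$ and $W^*$. It remains to see that $\C^\times G$ has index at most two in the normalizer of $G$ in $\GL(W)$.

For $\Sy_{n+1}$, an automorphism preserving transpositions is inner. For $G_4$, the outer automorphism group has order two. For $G(m,1,n)$, the normalizer permutes the coordinate hyperplanes, after passing to a subgroup of index two if $m=n=2$. A monomial matrix normalizing $G$ lies in $\C^\times G$.
\end{proof}

\begin{lm}\label{lm:BB}
In a polarized model of rank $n$ the set $Y^T$ is finite. Write $\pm h_1(y),\dots,\pm h_n(y)$, with $h_j(y)>0$, for the tangent weights at $y\in Y^T$. Then $Y$ has a filtration by closed $T$-stable subsets whose successive differences are subrepresentations of the $T_yY$, one for each $y$.
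\end{lm}
\begin{proof}
The manifold $Y^T$ is symplectic, and it is projective because it lies over $0$. Scaling acts on its symplectic form with weight two, but acts trivially on its cohomology. So $Y^T$ is finite. Now apply the Bia\l ynicki-Birula decomposition to a general contracting cocharacter of the torus generated by $T$ and scaling.
\end{proof}

\subsection{Thom spectra and the stringy product}\label{sec:product}
Let $I^2\ix$ be the double inertia stack, with evaluation maps $e_1,e_2$ and multiplication map $\mu$ to $I\ix$. On the sector of $g$ the class $\cs$ is $\sum_{0<\theta<1}\theta\,\mathbb T_{g,\theta}$, where $\mathbb T_{g,\theta}$ is the $e^{2\pi i\theta}$-eigenbundle of the tangent bundle. For a symplectic orbifold its rank is the integer $a(g)$, half the codimension of the sector. The obstruction bundle $\Rb$ on $I^2\ix$ satisfies
\begin{equation}\label{eq:pair}
\Rb=e_1^*\cs+e_2^*\cs-\mu^*\cs+T_\mu,
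\end{equation}
and the orbifold product is $x\star y=\mu_*(e_1^*x\cdot e_2^*y\cdot\operatorname{eu}(\Rb))$; see \cite{JKK,EJK}.

The $J$-homomorphism is a map from connective K-theory $ku$ to the Picard spectrum $\pic(\Sp[1/2N])$. The integer $2N$ is invertible on $\tau_{\ge2}\pic(\Sp[1/2N])$. Hence $J$ extends uniquely to the pushout of
\[
ku\longleftarrow\tau_{\ge2}ku\longrightarrow\tau_{\ge2}ku[1/2N].
\]
The infinite loop space of this pushout consists of the components of integral rank in $\Omega^\infty ku[1/2N]$. So each class $\xi$ of integral rank has a Thom spectrum and an invertible local system $\Lambda^\xi$, multiplicatively in $\xi$. The Thom classes in ordinary cohomology and in K-theory extend for the same reason.

We need \eqref{eq:pair} as a homotopy. Consider complex representations of the free group on $g,h$ which have no invariants and have finite image of exponent dividing $N$. They form a semisimple category, whose topological K-theory spectrum is a sum of copies of $ku$. Both sides of \eqref{eq:pair} are obtained by applying $ku$-linear maps, from this spectrum to $ku[1/2N]$, to the moving part of the tangent bundle. The two maps agree on $\pi_0$. They are therefore homotopic, by a homotopy which is unique up to homotopy because $\pi_1ku=0$. We fix one.

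\begin{df}
Write $\varpi$ for the maps from $I\ix$ and $I^2\ix$ to $X$, and set
\[
\cA=\pi_*\Lambda_Y,\qquad\cB=\varpi_*\Lambda^{-\cs}.
\]
Let $m_\cA$ be the cup product. The \emph{stringy product} $m_\cB$ is the composite
\[
\cB\otimes\cB\to\varpi_*\Lambda^{-e_1^*\cs-e_2^*\cs}\to\varpi_*\Lambda^{\Rb-e_1^*\cs-e_2^*\cs}\simeq\varpi_*\Lambda^{T_\mu-\mu^*\cs}\to\cB.
\]
The maps are restriction, the zero section of $\Rb$, the homotopy \eqref{eq:pair}, and the Gysin map $\mu_*\Lambda^{T_\mu}=\mu_*\mu^!\Lambda\to\Lambda$ of the proper immersion $\mu$.
\end{df}

This follows the pattern of the Cohen--Jones product in string topology \cite{CJ}. The global sections of $\cA$ and $\cB$ are the $\Lambda$-duals of $Y_+$ and $(I\ix)^\cs$. Under the Thom isomorphism, $m_\cB$ induces the orbifold product in cohomology and K-theory.

Since the orders of the stabilizers are invertible, $\varpi_*$ satisfies base change and the K\"unneth formula. Each step above is natural for maps inducing isomorphisms on stabilizers and moving parts. Each is also symmetric monoidal for products of orbifolds, because the K-theoretic data were chosen as maps and homotopies of spectra.

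\section{A canonical multiplicative McKay correspondence}\label{sec:local}

Fix a polarized model of rank $n$, and write $\varpi$ also for $V\to V/G$. If $g\in G$ has eigenvalues $e^{2\pi i\theta_j}$ on $W/W^g$, with $0<\theta_j<1$, put
\[
w(g)=\sum_j\theta_j,\qquad\delta(g)=\prod_j2\sin\pi\theta_j=\det(1-g\mid V/V^g)^{1/2}\in R^\times.
\]
Then $w(g)+w(g^{-1})=a(g)$, and
\begin{equation}\label{eq:det}
\det(1-g\mid W/W^g)=(-i)^{a(g)}\delta(g)e^{\pi iw(g)}.
\end{equation}

We have $\bB=\big(\bigoplus_g\varpi_*R_{V^g}[-2a(g)]\big)^G$. With $Z_g=Y\times_{V/G}V^g$, duality gives
\begin{equation}\label{eq:BM}
\Hom\big(\varpi_*R_{V^g}[-2a(g)],\bA[k]\big)=H^{BM}_{4n-2a(g)-k}(Z_g;R).
\end{equation}
By semismallness $\dim_\C Z_g\le2n-a(g)$. So the space of maps $\bB\to\bA$ is discrete, over every open set, and maps are given by cycles of dimension $2n-a(g)$. In particular they are equivariant for connected groups of automorphisms, and they induce maps on all slices.

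The equivariant cohomology of $\bB$ is $\big(\bigoplus_gR[t]1_g\big)^G$. By \eqref{eq:pair}, $1_g\star1_h$ is $1_{gh}$ times the Euler class of $\cs_g+\cs_h-\cs_{gh}$, where $\cs_g=w(g)L+w(g^{-1})L^{-1}$. Hence
\begin{equation}\label{eq:kappa}
\kappa(1_g)=t^{a(g)}e^{\pi iw(g^{-1})}\,g
\end{equation}
defines a ring embedding of $H_T^*(\bB)$ in $Z(RG)[t]$, where $Z(RG)$ is the center of the group ring.

\begin{df}
A map $\bB\to\bA$ is \emph{admissible} if it is an isomorphism and induces a ring homomorphism on the $T$-equivariant cohomology of every slice. Each slice carries the polarization inherited from $V$ and its own circle action.
\end{df}

\subsection{Procesi bundles}
Bezrukavnikov and Kaledin \cite[Theorem 2.3]{BK} proved that $Y$ carries a vector bundle $\cP$ with $\End\cP\cong\C[V]\rtimes G$ as $\C[V]^G$-algebras and $\Ext^{>0}(\cP,\cP)=0$. For any such bundle, $R\Gamma(\cP\otimes-)$ is a derived equivalence \cite[Proposition 2.2]{BK}. After a twist we may assume that $\cP^G=\mathcal O_Y$, and we then call $\cP$ a \emph{Procesi bundle}. That these bundles are controlled by slices of rank one is an idea of Losev \cite{Lo}.

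\begin{lm}\label{lm:procesi}
A Procesi bundle is equivariant for the centralizer of $G$ in $\GL(V)$. Near the fiber over $v$ it is induced, from $G_v$ to $G$, from the pullback of a Procesi bundle on the slice.
\end{lm}
\begin{proof}
Over the free locus, the invariant section identifies $\cP$ with $\varpi_*\mathcal O_V$. Near a point with a slice of rank one and cyclic stabilizer $C$, the bundle $\cP$ is induced from a sum of line bundles indexed by $\Irr C$. Each of these differs from the corresponding tautological line bundle by an exceptional divisor. Since $\cP$ is determined by its restriction to $Y_1$, it is determined by the multiplicities of these divisors.

As in Lemma~\ref{lm:models}, this description is invariant under the centralizer and descends to a reflexive sheaf on each slice. That sheaf has the defining properties of a Procesi bundle over a neighborhood of the origin, and hence everywhere by scaling.
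\end{proof}

The next formula is the analog of the character formula for simple modules at smooth points of Calogero--Moser spaces \cite{Go,Be}. We derive it from orthogonality alone.

\begin{lm}\label{lm:char}
There is a bijection $y\mapsto\chi_y$ from $Y^T$ to $\Irr G$ such that, for some integers $k_y$,
\[
\tr\big((g,z)\mid\cP_y\big)=z^{k_y}\chi_y(g)\,\frac{\prod_j(1-z^{h_j(y)})}{\det(1-zg\mid W)},\qquad\prod_jh_j(y)=\frac{|G|}{\chi_y(1)}.
\]
In particular, every $h_j(y)$ is invertible in $R$.
\end{lm}
\begin{proof}
Put $f_y(g,z)=\tr((g,z)\mid\cP_y)\det(1-zg\mid W)/\prod_j(1-z^{h_j(y)})$. The derived equivalence takes $\mathcal O_y$ to $\cP_y$ and preserves equivariant Euler forms. We compute these by Koszul resolutions, for $|z|=1$. On $Y$ the form of $\mathcal O_y$ and $\mathcal O_{y'}$ is $\delta_{yy'}\prod_j|1-z^{h_j(y)}|^2$. On $V$ the Koszul factor is $|\det(1-zg\mid W)|^2$. So the class functions $f_y(-,z)$ are orthonormal for general $z\in T$.

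Write $f_y=\sum_\chi f_{y,\chi}(z)\chi$. Each $f_{y,\chi}$ is an integral Laurent polynomial divided by $\prod_j(1-z^{h_j(y)})$, and is bounded on $T$. It is therefore an integral Laurent polynomial. Integrating $\sum_\chi|f_{y,\chi}|^2=1$ over $T$ shows that the squares of all the coefficients sum to $1$. Thus $f_y=\pm z^{k_y}\chi_y$, and the $\chi_y$ are distinct.

They exhaust $\Irr G$, since $|Y^T|$ is the rank of $K_0(Y)\cong K_0^G(V)$ by Lemma~\ref{lm:BB}. Finally, set $g=1$ and let $z\to1$. As $\cP$ has rank $|G|$, we get $|G|=\pm\chi_y(1)\prod_jh_j(y)$, and the sign is positive.
\end{proof}

Regard $\cP$ as a $G$-equivariant sheaf on $Y\times V$. The trace of $g$ on its derived restriction to $Y\times V^g$ is an $R$-linear combination of coherent sheaves on $Z_g$. Let $\zeta_g$ be the associated cycle of dimension $2n-a(g)$. By \eqref{eq:BM}, the cycles
\[
\frac{(-i)^{a(g)}}{|G|\,\delta(g)}\,\zeta_g
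\]
define a map from $\bigoplus_g\varpi_*R_{V^g}[-2a(g)]$ to $\bA$. Let $\Gamma_\cP$ be its restriction to $\bB$. It does not depend on the polarization. For surfaces, compare the formula in \cite{FT2}.

\begin{prop}\label{prop:adm}
The map $\Gamma_\cP$ is admissible.
\end{prop}
\begin{proof}
By Lemma~\ref{lm:procesi} the construction commutes with passing to slices; summation over the orbit of $v$ turns $1/|G|$ into $1/|G_v|$. So we need only work at the origin.

The direct image on $Y$ of the trace defining $\zeta_g$ is $\tr(g\mid\cP)$ times a Koszul factor, whose Chern character is $\delta(g)^2+O(t)$. Comparing leading terms of equivariant Chern characters gives
\[
\Gamma_\cP(1_g)=\frac{(-i)^{a(g)}\delta(g)}{|G|}\,\ch^T_{a(g)}\tr(g\mid\cP).
\]
Substitute $z=e^t$ in Lemma~\ref{lm:char} and use \eqref{eq:det}. The result is
\[
\Gamma_\cP(1_g)|_y=(-t)^{a(g)}e^{-\pi iw(g)}\frac{\chi_y(g)}{\chi_y(1)}=\frac{\chi_y(\kappa(1_g))}{\chi_y(1)}.
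\]
Normalized irreducible characters are ring homomorphisms on the center. By Lemma~\ref{lm:BB}, $H_T^*(Y;R)$ is free over $R[t]$ and embeds in $H^*_T(Y^T;R)$. So $\Gamma_\cP$ induces a ring homomorphism.

Next we show that this homomorphism is bijective. The localization formula and Lemma~\ref{lm:char} give
\[
\int_Y\Gamma_\cP(x)=\frac1{(-t^2)^n}\sum_\chi\frac{\chi(1)\chi(\kappa x)}{|G|^2}=\frac{\text{coefficient of $1\in G$ in }\kappa x}{(-t^2)^n\,|G|}.
\]
The module $H_T^*(\bB)$ has the class sums $c_g=\sum_{g'\sim g}1_{g'}$ as a basis. The compactly supported cohomology $H^*_{T,c}(\bB)$ is the submodule with basis $t^{2n-2a(g)}c_g$. By the last display, $\int_Y\Gamma_\cP(x)\Gamma_\cP(x')$ is a perfect $R[t]$-valued pairing between them.

Being a map of sheaves, $\Gamma_\cP$ preserves compact supports. Pairing with $\Gamma_\cP(H^*_{T,c}(\bB))$ therefore defines a left inverse of $H^*_T(\bB)\to H_T^*(Y;R)$. Both modules are free of rank $|\Irr G|$, so this map is bijective. Setting $t=0$ shows that $\Gamma_\cP$ is an isomorphism on the stalk at the origin.
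\end{proof}

\subsection{Removing the choices}
In rank one, the tautological bundle $(\pi^*\varpi_*\mathcal O_V)^{\vee\vee}$ is a Procesi bundle \cite{KV}. It is preserved by all automorphisms of the model. Call the resulting map \emph{standard}.

\begin{thm}\label{thm:canonical}
Each model $\tau$ has a unique admissible map $\Gamma_\tau$ which is standard on all slices of rank one. It is independent of the polarization, compatible with slices and products, and invariant under all linear automorphisms of $(V,G,Y)$.
\end{thm}
\begin{proof}
For a parabolic subgroup $H$, let $\El(H)\subset Z(RH)$ be spanned by the class sums of those $g$ with $V^g=V^H$. We use \eqref{eq:kappa}, with $t=1$, to identify sectors with group elements. The argument for \eqref{eq:BM} shows that maps between the summands defining $\bB$ are combinations of graphs of elements of $G$ carrying one fixed space onto another. So an endomorphism $\alpha$ of $\bB$ is a conjugation-invariant family of endomorphisms of the modules $\El(H)$. The center $Z(RG_v)$ is spanned by the elements induced from the $\El(H)$ with $H\subset G_v$, and the action of $\alpha$ on it commutes with induction.

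By Proposition~\ref{prop:adm}, the admissible maps form a torsor under the group $\mathcal W$ of those $\alpha$ which act by ring automorphisms on every $Z(RG_v)$. Such an automorphism permutes the primitive idempotents. Existence and uniqueness thus amount to the bijectivity of
\[
\mathcal W\longrightarrow\prod_C\Sy(\Irr C),
\]
where $C$ runs over the conjugacy classes of parabolic subgroups of rank one.

\emph{Injectivity.} Let $\alpha$ be in the kernel, and let $H$ be parabolic of rank at least two. By induction $\alpha$ fixes everything induced from proper parabolic subgroups of $H$. If $H$ is reducible, these elements generate $Z(RH)$. Otherwise it suffices to check that an irreducible character $\chi$ is determined by the restrictions of $\chi/\chi(1)$ to proper parabolic subgroups.

For symmetric groups and $G(m,1,k)$, the branching rule recovers the set of multipartitions obtained by deleting one box. This set determines the multipartition, except that it does not separate $(2)$ from $(1,1)$ in a single component. Those two are separated by $\Sy_2\subset G(m,1,2)$. For $G_4$, the values of $\chi/\chi(1)$ at a reflection are $0$, $\epsilon$ and $-\epsilon/2$ with $\epsilon^3=1$. These seven numbers are distinct.

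\emph{Surjectivity.} We may assume that $G$ is irreducible. The maps $g\mapsto g^{-1}$ and $g\mapsto\varepsilon(g)g$, for a linear character $\varepsilon$, define elements of $\mathcal W$. They suffice for $\Sy_{n+1}$ and $G_4$, where the target is $\Sy_2$ and $\Sy_3$ respectively.

For $G(m,1,n)$ the target is $\Sy_m\times\Sy_2$, or $\Sy_m$ if $n=1$. The sign of the underlying permutation accounts for $\Sy_2$. Each parabolic subgroup is conjugate to $G(m,1,k)\times\prod_j\Sy_{\lambda_j}$. Let $\sigma\in\Sy_m$ act on its class functions by permuting the components of the multipartitions which label $\Irr G(m,1,k)$. This preserves degrees of characters, so it is a ring automorphism of the center.

It also commutes with parabolic induction. Indeed, in terms of symmetric functions in alphabets $X_1,\dots,X_m$, induction from $G(m,1,k)\times\Sy_l$ to $G(m,1,k+l)$ is
\[
f\otimes f'\longmapsto f\cdot f'[X_1+\dots+X_m]
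\]
\cite[I, Appendix B]{Ma}, and $\sigma$ permutes the alphabets. Being unitary, $\sigma$ preserves $\El(H)$, which is the orthogonal complement of the properly induced functions. So it defines an element of $\mathcal W$ with image $(\sigma,1)$.

Compatibility with slices and products follows from uniqueness. A polarization of a product is a sum of polarizations. In an irreducible model, conjugacy of maximal tori shows that two polarizations are related by a connected group of automorphisms, possibly followed by the exchange of $W$ and $W^*$. Neither changes the set of admissible maps. So $\Gamma_\tau$ is independent of the polarization and invariant under $\Aut(\tau)$. Finally, the connected centralizer of $G$ in $\GL(V)$ acts transitively on invariant symplectic forms. Together with $\Aut(\tau)$ it generates all linear automorphisms.
\end{proof}

\section{Circle-equivariant stable maps}\label{sec:circle}

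Let $I$ be the fiber of $\Lambda\to HR$, and write $S^{kL}$ for the virtual representation sphere.

\begin{thm}\label{thm:circle}
If $k\ge-2(p-1)$ for every prime $p\nmid2N$, then $\pi_0$ and $\pi_{-1}$ of $(S^{kL}\wedge I)^{hT}$ vanish.
\end{thm}
\begin{proof}
The homotopy groups of $I$ are finite, so $I$ is the product of its completions at the primes $p\nmid2N$. Fix such a prime, let $\Sp_p$ be the $p$-complete sphere, and put $M_k=(S^{kL}\wedge\Sp_p)^{hT}$. Since $H^*(BT)$ is even, it suffices to prove that $\pi_{-1}M_k=0$ and that the Hurewicz map $\pi_0M_k\to H^{2k}(BT;\Z_p)$ is bijective.

\emph{The case $k=0$.} We have $M_0=\lim_j\Sp_p^{hC_{p^j}}$. By the Segal conjecture for cyclic groups \cite{Ra1}, the $j$th term is connective, and its $\pi_0$ is the Burnside ring of $C_{p^j}$ tensored with $\Z_p$. Its homotopy groups are compact, so there are no $\lim^1$ terms. Modulo multiples of the unit, restriction between these Burnside rings is divisible by $p$. Hence $\pi_0M_0=\Z_p\cdot1$ and $\pi_{-1}M_0=0$.

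\emph{The case $k>0$.} For every integer $k$ there is a norm sequence
\begin{equation}\label{eq:norm}
\Sigma\,\CP^\infty_k\wedge\Sp_p\longrightarrow M_k\longrightarrow\Sp_p^{tT},
\end{equation}
where $\CP_k^\infty$ is the Thom spectrum of $kL$ over $BT$. We have identified the Tate spectra for different $k$ using the Euler class $S^0\to S^L$, whose cofiber is a free cell. For $k\ge0$ the first term has no homotopy in degrees $\le0$. So $M_0\to M_k$ is bijective on $\pi_0$ and $\pi_{-1}$. The generator of $\pi_0M_k$ has Hurewicz image $t^k$.

\emph{The case $k=-m<0$.} Put $q=2p-2$, so that $m\le q$. In degrees $0<i<2q$ the group $\pi_i\Sp_p$ vanishes unless $i=q-1$ or $2q-1$ \cite[Chapter 1]{Ra2}. In the fiber sequence
\[
M_{-m}\longrightarrow M_0\longrightarrow\Map(\CP^{m-1}_+,\Sp_p)
\]
the second map is therefore bijective on $\pi_0$. It follows that $\pi_{-1}M_{-m}=0$, and that $\pi_0M_{-m}$ maps to zero in $\pi_0M_0=\pi_0\Sp_p^{tT}$. By \eqref{eq:norm}, it remains to show that $\pi_{-1}\CP^\infty_{-m}$ vanishes at $p$.

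Power maps split $\CP^\infty_{-m}$ at $p$ according to the dimensions of its cells modulo $q$. By the above description of $\pi_i\Sp_p$, only the summand with cells in dimensions divisible by $q$ can contribute. We may assume that its bottom cell has dimension $-jq$ with $j=1$ or $2$. Since $P^1t^s=s\,t^{s+p-1}$, the operation $(P^1)^j$ is nonzero on the bottom class. As the cells are even, there is a map from this summand to $\Sigma^{-jq}BP$ of degree one on the bottom cell. The mod $p$ cohomology of $BP$ in degrees below $3q$ has basis $1$, $P^11$, $(P^1)^21$, so the map is a homology isomorphism in degrees below $q$. The group in question is thus $\pi_{jq-1}BP=0$.
\end{proof}

Now let $\tau$ be an irreducible model, and let $\iota$ be the inclusion of the origin in $V/G$. For $\cC=\cB$ or $\cB\otimes\cB$, consider the spectra of equivariant $\Lambda$-linear maps
\[
M(\cC)=\Map(\iota^*\cC,\iota^!\cA)^{h\Pi_\tau},\qquad\overline M(\cC)=\Map(\iota^*\cC,\iota^!\bA)^{h\Pi_\tau}.
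\]

\begin{crl}\label{cor:obstr}
We have $\pi_{-1}M(\cC)=0$, and $\pi_0M(\cC)\to\pi_0\overline M(\cC)$ is bijective. An element of the latter group vanishes if the map $H_T^*(\iota^*\overline\cC)\to H_T^*(Y;R)$ which it induces is zero.
\end{crl}
\begin{proof}
The kernel of $T\to\Pi_\tau$ has invertible order. By Lemma~\ref{lm:small} and the Becker--Gottlieb transfer, the $\Pi_\tau$-homotopy fixed points of a $\Lambda$-module are then a natural retract of its $T$-homotopy fixed points. So we may replace $\Pi_\tau$ by $T$.

Complex conjugation identifies $S^L$ with $S^{L^{-1}}$. Hence $J$ vanishes on $L-L^{-1}$, and on its multiples by elements of $\Z[1/2N]$. The centralizer of $g$ has invertible order and acts trivially on the homotopy groups of $\Lambda^{-\cs_g}$. It follows that $\iota^*\cB$ is the sum of the $\Lambda^{-a(g)L}$ over conjugacy classes. Thus $\iota^*\cC$ is a sum of modules $\Lambda^{-aL}$ with $a\ge0$.

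By scaling, $\iota^!\cA$ is the spectrum of compactly supported sections of $\Lambda$ on $Y$. The map $z\mapsto z^h$ induces an equivalence $\Lambda^L\simeq\Lambda^{L^h}$ when $h$ is invertible. So by Lemmas~\ref{lm:BB} and~\ref{lm:char}, $\iota^!\cA$ has a finite equivariant filtration with quotients $\Lambda^{-mL}$, where $m\le2n$.

The fiber of $M(\cC)\to\overline M(\cC)$ is therefore filtered by the spectra $(S^{(a-m)L}\wedge I)^{hT}$. By Lemma~\ref{lm:small} we have $a-m\ge-2n\ge-2(p-1)$, and Theorem~\ref{thm:circle} applies. The same filtration shows that $\overline M(\cC)$ has only even homotopy. This proves the first two claims.

Finally, $\iota^*\overline\cC$ is equivariantly a sum of shifts of $R$. A map out of it is thus determined by its effect $H_T^*(\iota^*\overline\cC)\to H^*_{T,c}(Y;R)$. The target is free over $R[t]$, so by localization it embeds in $H_T^*(Y;R)$.
\end{proof}

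\section{The universal orbifold and its cells}\label{sec:cells}

The idea of assembling a universal space from the classifying spaces of the symmetry groups of singularities comes from the theory of Thom polynomials; see \cite{RS}. We need a version which takes products into account.

\begin{df}
An object of the category $\M$ is a triple $(\ix,Y,\omega)$. Here $\ix$ is an orbifold, and $Y\to X$ is a resolution which near each point is the product of a model with a manifold. The datum $\omega$ is an invariant symplectic form on the moving part of each tangent space. We require that, for each chart $[U/G]$ and subgroup $H\subset G$, these forms restrict to a holomorphic form on the normal bundle of $U^H$.

A morphism is a holomorphic map which is bijective on stabilizers, induces symplectic isomorphisms on moving parts, and pulls back the resolution of the target to that of the source.
\end{df}

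We denote objects simply by $\ix$. The pair in the Main Results is one, by Lemma~\ref{lm:models}. In suitable charts a morphism has the form $(v,z)\mapsto(v,\varphi(v,z))$ with $\varphi$ invariant, so morphisms preserve the type of each point. Products make $\M$ symmetric monoidal. The sheaves $\cA$ and $\cB$, with their products, do not involve $\omega$ and are compatible with pullbacks and external products.

\begin{lm}\label{lm:natural}
The maps $\Gamma_\tau$ glue to isomorphisms $\Gamma_\ix\colon\bB\to\bA$ for $\ix\in\M$. These are independent of $\omega$ and compatible with pullbacks and products.
\end{lm}
\begin{proof}
By \eqref{eq:BM}, maps $\bB\to\bA$ form a sheaf of sets. In view of Theorem~\ref{thm:canonical}, we need only check compatibility with a map $f$ between charts which preserves their centers. The family $f_s(x)=f(sx)/s$ joins $f$ to its linear part. It respects the resolutions, by their description in the proof of Lemma~\ref{lm:models}. The maps $f_s^*\Gamma_\tau$ form a map between sheaves which are constant in $s$, so they do not depend on $s$. For $s=0$ we use the linear invariance in Theorem~\ref{thm:canonical}.
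\end{proof}

A \emph{fiber inclusion} is a morphism of $\M$ which, after forgetting $\omega$, has the form $\ix\times\{s\}\to\ix\times\Delta$ for a convex open set $\Delta\subset\C^k$. Let $\cH$ be the $\infty$-category of presheaves of spaces on $\M$ which satisfy descent for open covers and invert fiber inclusions. Covers and fiber inclusions are stable under products with objects. So Day convolution makes $\cH$ presentably symmetric monoidal, and its commutative algebras are the lax symmetric monoidal presheaves that lie in $\cH$ \cite[2.2.1, 2.2.6]{HA}. We identify objects of $\M$ with their images in $\cH$.

Call a set $\cU$ of types \emph{open} if it is closed under taking slices. Let $\M_\cU$ consist of the objects all of whose points have types in $\cU$. Let $\one_\cU\in\cH$ take the value a point on $\M_\cU$ and the empty space elsewhere. Then $\Map(\one_\cU,F)=\lim_{\M_\cU}F$, and a map to $\one_\cU$ is unique if it exists.

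For a type $\tau=(V,G,Y)$ and a holomorphic principal $\Pi_\tau$-bundle $Q$ over a manifold, put $V_Q=[(Q\times V)/\Aut(\tau)]\in\M$. Let $V_Q^\circ$ be the complement of its zero section. The \emph{cell} of type $\tau$ is the map
\[
j_\tau\colon\ \partial_\tau=\colim_QV_Q^\circ\longrightarrow\colim_QV_Q=D_\tau,
\]
where the colimits are over the category of all such bundles. Since bundles are locally trivial, $D_\tau$ is the bar construction for the action of $\Pi_\tau$ on $[V/G]$. Likewise, $\partial_\tau$ is the bar construction for its action on $[(V\smallsetminus0)/G]$.

\begin{lm}\label{lm:cell}
Suppose that $\cU$ and $\cU'=\cU\sqcup\{\tau\}$ are open. Then $\one_{\cU'}$ is the pushout of $\one_\cU\leftarrow\partial_\tau\to D_\tau$.
\end{lm}
\begin{proof}
We use deformation to the normal cone, as in the purity theorem of \cite{MV}. Let $F\in\cH$ and fix a point $s$ of $\lim_{\M_\cU}F$. For $\ix\in\M_{\cU'}$, the points of type $\tau$ form a closed subset $Z\subset X$, which is a manifold. Let $E(\ix)$ be the fiber of $F(\ix)\to F(\ix\smallsetminus Z)$ over $s$. The functor $\ix\mapsto\ix\smallsetminus Z$ is right adjoint to the inclusion of $\M_\cU$. Hence $\lim E$ is the fiber of $\lim_{\M_{\cU'}}F\to\lim_{\M_\cU}F$ over $s$. We must show that
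\begin{equation}\label{eq:restrict}
\lim_{\M_{\cU'}}E\longrightarrow\lim_QE(V_Q)
\end{equation}
is an equivalence.

By descent, $E(\ix)$ is unchanged when $\ix$ is replaced by a neighborhood of $Z$. So $E$ defines a sheaf $E_\ix$ on $Z$. Applying invariance under fiber inclusions in product charts shows that $E_\ix$ is locally constant.

Let $Q(\ix)\to Z$ be the bundle of isomorphisms from $\tau$ to the normal models, taken modulo $G$. The normal bundle of the stratum is $V_{Q(\ix)}$. Let $\mathscr D\to\C$ be the deformation to this normal bundle, with parameter $\lambda$. A chart $(v,z)$ on $\ix$ gives a chart $(v/\lambda,z,\lambda)$ on $\mathscr D$. In this chart the resolution extends across $\lambda=0$ by Lemma~\ref{lm:models}, and so do the forms $\lambda^{-2}\omega$. We obtain morphisms
\[
\ix\longrightarrow\mathscr D\longleftarrow V_{Q(\ix)}
\]
in $\M_{\cU'}$, natural in $\ix$. The closed stratum of $\mathscr D$ is $Z\times\C$, and near it both morphisms are locally fiber inclusions. Thus $E_{\mathscr D}$ restricts to $E_\ix$ on $Z\times\{1\}$ and to $E_{V_{Q(\ix)}}$ on $Z\times\{0\}$. Sections of locally constant sheaves are homotopy invariant, so $E$ inverts both morphisms.

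It follows that restriction along the endofunctor $\ix\mapsto V_{Q(\ix)}$ induces an equivalence on $\lim E$. The other composite, $Q\mapsto Q(V_Q)$, is isomorphic to the identity. By the two-out-of-six property, \eqref{eq:restrict} is an equivalence.
\end{proof}

There are countably many types, and increasing unions of open sets of types give colimits in $\cH$. So every $\one_\cU$ is built from the cells $j_\tau$ with $\tau\in\cU$, in order of rank.

Let $\cU_n$ be the set of types whose irreducible factors have rank at most $n$, and put $\one_n=\one_{\cU_n}$. Since $\cU_n$ is closed under products, $\one_n$ is a commutative algebra. The algebra $\one_0$ is represented by a point, so it is the unit of $\cH$.

\begin{thm}\label{thm:cells}
Let $j\colon\partial\to D$ be the coproduct of the cells of the irreducible types of rank $n$. Then $\one_n$ is the pushout, in commutative algebras, of
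\[
\one_{n-1}\longleftarrow\Sym\partial\longrightarrow\Sym D.
\]
\end{thm}
\begin{proof}
Write $\square$ for the pushout product of maps. The pushout has the usual filtration $\one_{n-1}=K_0\to K_1\to\cdots$, in which $K_r$ is obtained from $K_{r-1}$ by attaching the map
\begin{equation}\label{eq:layer}
\one_{n-1}\otimes(j^{\square r})_{h\Sy_r}.
\end{equation}
One gets it by filtering each tensor power of $\partial\to D$ by the number of factors $D$, and then applying $\one_{n-1}\otimes_{\Sym\partial}-$; see \cite[Appendix B]{Wh}.

Let $\one_{n,r}$ correspond to the open set of types in $\cU_n$ with at most $r$ factors of rank $n$. The source and target of \eqref{eq:layer} map to $\one_{n,r-1}$ and $\one_{n,r}$ respectively. We claim that the resulting square is a pushout. By induction this gives $K_r\simeq\one_{n,r}$, and the theorem follows on passing to the colimit.

By Lemma~\ref{lm:cell}, the map \eqref{eq:layer} is built from the maps $j_\sigma\square(j^{\square r})_{h\Sy_r}$ with $\sigma\in\cU_{n-1}$, in order of the rank of $\sigma$. We have
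\[
j_\sigma\,\square\,(j^{\square r})_{h\Sy_r}\simeq\coprod_{\{\tau_1,\dots,\tau_r\}}j_{\sigma\times\tau_1\times\dots\times\tau_r},
\]
where the coproduct is over multisets of irreducible types of rank $n$. To see this, use the bar constructions and two facts. First, the complement of the origin in a product is covered by the open sets on which one component is nonzero. Second, by uniqueness of factorization, $\Pi_{\sigma\times\tau_1\times\dots\times\tau_r}$ is the product of $\Pi_\sigma$ and the groups $\Pi_\tau\wr\Sy_{r_\tau}$, where $r_\tau$ is the multiplicity of $\tau$.

By Lemma~\ref{lm:cell} again, $\one_{n,r}$ is built from $\one_{n,r-1}$ by attaching exactly these cells, in the same order. The attaching maps agree because maps to any $\one_\cU$ are unique. The claim follows by pasting pushout squares.
\end{proof}

\section{Lifting the correspondence to the sphere spectrum}\label{sec:lift}

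\begin{thm}\label{thm:main}
For every $\ix\in\M$ there are an equivalence $u\colon\cB\to\cA$ lifting $\Gamma_\ix$ and a homotopy
\[
h\colon m_\cA\circ(u\otimes u)\simeq u\circ m_\cB.
\]
They can be chosen compatibly with all morphisms and products in $\M$.
\end{thm}
\begin{proof}
Let $F(\ix)$ be the space of pairs $(u,h)$, where $u\colon\cB\to\cA$ is a map with $\bar u=\Gamma_\ix$ and $h$ is a homotopy as above. The condition on $\bar u$ is local, since maps $\bB\to\bA$ form a sheaf of sets. So $F$ satisfies descent. It inverts fiber inclusions, because pullback of sheaves along $X\times\Delta\to X$ is fully faithful. By Section~\ref{sec:product} and Lemma~\ref{lm:natural}, external products make $F$ a commutative algebra in $\cH$.

We construct compatible maps of commutative algebras $\one_n\to F$, starting with the unit for $n=0$. By Theorem~\ref{thm:cells}, it suffices to show that every map $\partial_\tau\to F$ extends to $D_\tau$ when $\tau$ is irreducible. That is, we are given a $\Pi_\tau$-equivariant pair $(u^\circ,h^\circ)$ away from the origin of $V/G$, and must extend it equivariantly across the origin. For $\cC=\cB$ or $\cB\otimes\cB$, recollement gives a fiber sequence
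\begin{equation}\label{eq:recoll}
M(\cC)\longrightarrow\Map_{\Pi_\tau}(\cC,\cA)\longrightarrow\Map_{\Pi_\tau}(\cC^\circ,\cA^\circ),
\end{equation}
and there is a similar one over $R$. We apply Corollary~\ref{cor:obstr} three times.

First, $\pi_{-1}M(\cB)=0$, so $u^\circ$ extends to a map $u$.

Second, $\bar u-\Gamma_\tau$ vanishes away from the origin, so it comes from $\pi_0\overline M(\cB)$. We lift it to $\pi_0M(\cB)$ and subtract the lift from the extension $u$. Now $\bar u=\Gamma_\tau$.

Third, the map $m_\cA(u\otimes u)-um_\cB$, together with the nullhomotopy $h^\circ$ of its restriction, defines a class $o\in\pi_0M(\cB\otimes\cB)$. By \eqref{eq:recoll}, $h^\circ$ extends exactly when $o=0$. On $T$-equivariant cohomology, $o$ induces the map
\[
x\otimes y\longmapsto\Gamma_\tau(x)\Gamma_\tau(y)-\Gamma_\tau(x\star y).
\]
This is zero because $\Gamma_\tau$ is admissible. Hence $o=0$, and the pair extends.

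The colimit of the $\one_n$ is the terminal presheaf, so we obtain compatible points of all the spaces $F(\ix)$. On each stalk, the cofiber of $u$ is a bounded-below $\Lambda$-module which vanishes after extension of scalars to $R=\pi_0\Lambda$. It is therefore zero, and $u$ is an equivalence.
\end{proof}

In particular, the stringy product is homotopy associative and commutative. We did not need to know this in advance.

\begin{proof}[Proof of the Main Results]
Taking global sections in Theorem~\ref{thm:main} gives a multiplicative equivalence between the duals of $\Lambda\wedge(I\ix)^\cs$ and $\Lambda\wedge Y_+$. Both modules are perfect, since $\ix$ has finite type and its stabilizers have invertible order. So we may dualize. Smashing $u$ with $E$ before taking sections gives the ring isomorphisms in (a), naturally for all maps of spectra $E$.

For (b) and (c), take $E=H\Z$, $H\mathbb F_p$ or $KU$ and apply the Thom isomorphism. The Thom class $U$ of a vector bundle $\xi$ satisfies $P(U)=q(\xi)U$ in cohomology. In K-theory, oriented so that the Euler class is $\lambda_{-1}(\xi^*)$, it satisfies $\psi^j(U)=\theta^j(\xi^*)U$, and $\psi^j$ is stable once $j$ is inverted. Apply these formulas to $N\cs$ and take the unique $N$th roots with constant terms $1$ and $j^{\operatorname{rk}\cs}$ respectively. This gives the same formulas for $\cs$, with $\theta^j(\cs^*)$ defined by the binomial series as in \cite{EJK}.
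\end{proof}

\section{Examples}

\subsection{A family of $A_1$ singularities}
Let $\{\pm1\}$ act on a bundle $\mathcal E$ of rank two with Chern roots $t_1,t_2$. The resolution retracts onto $\mathbb P(\mathcal E)$. With $2$ inverted, its cohomology is generated over that of the base by a class $x$ of degree two with $x^2=(t_1-t_2)^2/4$. On the twisted sector we have $\cs=\mathcal E/2$. If $U$ is the Thom class of $\cs$, then
\[
P^1x=\Big(\frac{t_1-t_2}2\Big)^{p-1}x,\qquad P^1U=\frac{t_1^{p-1}+t_2^{p-1}}2\,U.
\]
The coefficients agree when $t_1+t_2=0$, as Theorem~\ref{thm:main} requires, but they differ for the universal bundle. So even the additive part of that theorem needs the form $\omega$.

\subsection{Cotangent bundles}
\begin{proof}[Proof of Corollary~\ref{cor:intro}(a)]
The stabilizers of $\ix=T^*\iy$ preserve the vertical tangent spaces, so the Main Results apply. The stack $I\ix$ retracts onto $I\iy$, and $a(g)$ is the codimension of the sector of $g$ in $\iy$.

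We recall the comparison with the virtual product \cite{GLSUX}. Let $\Rb'$ and $\Rb''$ be the obstruction bundles formed from the tangent and cotangent bundles of $\iy$, and let $\mathcal N$ be the normal bundle of $\mu\colon I^2\iy\to I\iy$. On the zero section, the orbifold product of $\ix$ is defined by the Euler class of $\Rb'+\Rb''+\mathcal N^*$. The virtual product is defined by that of $\Rb'+(\Rb'')^*+\mathcal N$. By \eqref{eq:pair} the two differ by the sign
\[
(-1)^{w(g^{-1})+w(h^{-1})-w((gh)^{-1})},
\]
where $w$ is the age on $\iy$. Multiplying the sector of $g$ by $e^{\pi iw(g^{-1})}$ removes this sign. So the virtual cohomology of $\iy$ is isomorphic to $H^*(Z)$ as a graded $R$-algebra.

Over $\C$, the augmentation completion of the topological K-theory of $I\iy$ is the K-theory of its homotopy type, with complex coefficients. The inertial Chern character identifies this ring with the even virtual cohomology, and carries $\widetilde\psi^j$ to multiplication by $j^d$ in degree $2d$. These are identities of characteristic classes, proved in \cite[Sections 2 and 5]{EJK}, and they hold equally for topological bundles. The ordinary Chern character does the same on $Z$. The resulting ring isomorphism thus preserves Adams operations, and hence $\lambda$-operations.
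\end{proof}

\subsection{Hilbert schemes and generalized Kummer varieties}
\begin{proof}[Proof of Corollary~\ref{cor:intro}(b)]
By deformation we may assume that $Y$ resolves $M/\Sy_n$. Here $M$ is either $S^n$ for a projective K3 surface $S$, or the kernel of the sum map $A^n\to A$ for an Abelian surface $A$. Take $N=n!$ and localize at $p$. By the Main Results and transfer, $\Sigma^\infty Y_+$ is a retract of a finite sum of Thom spectra $(M^g)^{\cs_g}$. A retract of a finite wedge of $p$-local spheres is again such a wedge, so it suffices to split these Thom spectra.

In the Kummer case $M^g$ is a disjoint union of tori and the eigenbundles are trivial. Tori split stably into spheres.

In the K3 case, let $g$ have cycles of lengths $\lambda_1,\dots,\lambda_\ell$. Then $M^g=S^\ell$, and $\cs_g$ is the sum of the classes $\frac12(\lambda_j-1)TS$ pulled back from the factors. The first nonzero homotopy group of $\tau_{\ge2}\pic(\Sp_{(p)})$ is $\Z/p$, in degree $2p-2$. So $J(TS-2)$ vanishes for $p\ge5$. For $p=3$ it is detected by $c_1^2-2c_2=-48$ in $H^4(S;\Z/3)$, and vanishes again. Thus $(M^g)^{\cs_g}$ is a suspension of $\Sigma^\infty S^\ell_+$. Finally, $S$ splits stably at odd primes, because its top cell is attached to its $2$-cells by multiples of the Hopf map $\eta$.
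\end{proof}

\end{document}
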